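\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}
\newcommand{\M}{\mathfrak M}
\newcommand{\DT}{\mathcal D_T}
\newcommand{\dg}[1]{\mathbf{#1}}
\newcommand{\res}{\mathord{\upharpoonright}}
\newcommand{\ins}[1]{\langle #1\rangle}

\begin{document}

\title{Strong minimal covers and the extension of finite initial segments of the Muchnik lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove that the class of Turing degrees with a strong minimal cover is complete analytic, so that Spector's problem of characterizing this class has no Borel solution. We also answer a question of Lewis by constructing a degree that has neither a strong minimal cover nor the cupping property. Both results follow from a theorem that prescribes all the degrees to which a minimal degree fails to cup.
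\end{abstract}

\section{Introduction}

The Muchnik lattice $\M_w$ consists of the sets $\mathcal A\subseteq\omega^\omega$ modulo the preorder in which $\mathcal A$ is below $\mathcal B$ when every member of $\mathcal B$ computes a member of $\mathcal A$. For a poset $P$ let $H(P)$ be the lattice of its downward closed subsets. Sending $\mathcal A$ to the set of Turing degrees that compute no member of $\mathcal A$ gives an isomorphism $\M_w\cong H(\DT)$. Terwijn~\cite{Terwijn} determined which finite lattices occur as intervals and as initial segments of $\M_w$, using the existence theorems for finite initial segments of $\DT$ \cite{Lachlan,Lerman}. In this paper we consider the next question: in which ways can a \emph{given} finite initial segment be continued?

For chains this is one of the oldest problems of degree theory. A degree $\dg b$ is a \emph{strong minimal cover} of $\dg a$ if the degrees $<\dg b$ are exactly the degrees $\leq\dg a$. A three-element initial segment of $\M_w$ corresponds to a minimal Turing degree $\dg a$, and it extends to a four-element linear one exactly when $\dg a$ has a strong minimal cover. The problem of characterizing the degrees with a strong minimal cover goes back to Spector~\cite{Spector}, and Yates asked whether all minimal degrees have one (cf.\ \cite{Lewis07}).

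Say that $\dg a$ \emph{cups to} $\dg c>\dg a$ if $\dg a\vee\dg d=\dg c$ for some $\dg d<\dg c$, and that $\dg a$ has the \emph{cupping property} if it cups to every $\dg c>\dg a$. This property excludes a strong minimal cover. It holds for the array nonrecursive degrees (Downey, Jockusch and Stob~\cite{DJS}) and for the PA degrees (Ku\v cera, cf.\ \cite{Lewis07}). Strong minimal covers exist for the c.e.\ traceable degrees (Ishmukhametov~\cite{Ish}, who thereby solved Spector's problem for the c.e.\ degrees), for the hyperimmune-free degrees that are not fixed point free (Lewis~\cite{Lewis07}), and for the 2-random degrees (Barmpalias and Lewis~\cite{BL}). All of these criteria are arithmetical. Lewis~\cite{Lewis07} recorded the open question whether every degree has either a strong minimal cover or the cupping property; see also~\cite{BDL}.

We prove the following. Below, $[S]$ is the set of infinite branches of $S$.

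\begin{theorem}\label{main}
Let $L$ be a finite distributive lattice with at least two elements. There is a continuous map $S\mapsto A_S$ from trees $S\subseteq\omega^{<\omega}$ to reals such that $\dg a=\deg_T(A_S)$ is minimal and hyperimmune-free, and there are degrees $\dg b_f$, $f\in[S]$, with the following properties.
\begin{enumerate}
\item $[\dg a,\dg b_f]\cong L$, and every nonzero degree $\leq\dg b_f$ lies in this interval.
\item If $f\neq g$ then $\dg a$ is the greatest lower bound of $\dg b_f$ and $\dg b_g$.
\item $\dg a$ cups to every $\dg c>\dg a$ that is not below any $\dg b_f$.
\end{enumerate}
\end{theorem}

\noindent
Item 3 concerns all degrees above $\dg a$, and it is what distinguishes this from the usual theorems on initial segments. In Section~\ref{final} we derive these consequences:
\begin{itemize}
\item Having a strong minimal cover is $\mathbf\Sigma^1_1$-complete, and the cupping property is $\mathbf\Pi^1_1$-complete. Hence neither has an arithmetical, or even a Borel, characterization.
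\item The number of strong minimal covers of a minimal degree can be any finite number, $\aleph_0$, or $2^{\aleph_0}$.
\item Some degree has neither a strong minimal cover nor the cupping property.
\item For every $n\geq3$, $\M_w$ has a maximal linear initial segment with $n$ elements.
\end{itemize}

The generic object $A$ consists of a perfect tree $T(A)$ and a $\Pi^0_1(A)$ class $K(A)$. The degrees $\dg b_f$ come from members $Y$ of $K(A)$. For item~3 we want the paths of $T(A)$ not to compute $A$, whereas for item~1 everything noncomputable below $A\oplus Y$ has to compute $A$. The main step (Section~\ref{coding}) shows that a requirement of the second kind can be met by giving up at most one path of $T(A)$ for each $Y$.

The use of a tree of cone avoiding paths to obtain cupping, and of colourings of a wide tree to obtain such a tree, is taken from Lewis's proof of Ku\v cera's theorem~\cite{Lewis07}. Some paths have to be given up, since every noncomputable perfect tree computes one of its noncomputable paths (Lewis~\cite{Lewis08}). Our conditions descend from the bushy tree forcing of Kumabe and Lewis~\cite{KL}; cf.\ \cite{KM}, and \cite{CGM} for strong minimal covers obtained by that method. The use of norms is as in creature forcing~\cite{RS}. Section~\ref{classes} adapts the splitting arguments for distributive initial segments \cite{Lachlan,Kanovei} and the $\Pi^0_1$ classes with pairwise incomparable members of Jockusch and Soare~\cite{JS}. Lemma~\ref{switching} uses the idea of extracting randomness from two independent sources~\cite{CG}.

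As in~\cite{Terwijn}, $J(L)$ is the poset of nonzero join-irreducible elements of $L$, so that $L\cong H(J(L))$, and $(x]=\{y:y\leq x\}$. We list the Turing functionals as $\Phi_e$. A functional is \emph{total} if it yields an element of $2^\omega$ on every oracle from the computably compact space under consideration. We use two standard facts: every set computable from an oracle of hyperimmune-free degree is the value of a total functional, and a $2^\omega$-valued functional defined on all of a $\Pi^0_1$ class agrees there with a total one. We also use the product Ramsey theorem~\cite{GRS}: for all $d,k,q$ there is $M$, primitive recursive in $d,k,q$, such that every $k$-colouring of $([M]^2)^d$ is constant on some $[H_1]^2\times\dots\times[H_d]^2$ with all $|H_i|=q$. The same holds with points in place of pairs.

\section{States and blocks}

Fix $L$, and put $J=J(L)$ and $\Theta=2^J$. If $\eta$ is a finite or infinite sequence over $\Theta$ and $I\subseteq J$, then $\eta^I$ is obtained by restricting every letter of $\eta$ to $I$. An \emph{equation for coordinate $i$} is a condition $Y(i)=u(Y\res i)$ on $Y\in\Theta^\omega$, where $u:\Theta^i\to\Theta$ and for each $x\in J$ the bit $u(\eta)(x)$ depends only on $\eta^{(x]}$.

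We use a computable sequence of numbers $N_n\geq2$, specified below. A \emph{node} of length $n$ is an element of $V_n=\prod_{i<n}N_i$.

\begin{definition}
A \emph{state} $\alpha$ of height $n$ consists of
\begin{itemize}
\item a nonempty tree of nodes of length $\leq n$ in which every node of length $<n$ has exactly two immediate successors, and
\item \emph{instructions} $c_0,\dots,c_{n-1}$, where $c_s$ is a set of equations for coordinates $\leq s$, and altogether no coordinate receives two equations.
\end{itemize}
A coordinate is \emph{bound} if it has received an equation, and \emph{free} otherwise. $K(\alpha)\subseteq\Theta^n$ is the set of solutions of the equations. $\Omega_n$ is the set of states of height $n$. An infinite state $A$ is identified with the function $n\mapsto A\res n$. Its tree is $T(A)$ and its set of solutions is $K(A)\subseteq\Theta^\omega$.
\end{definition}

A solution is determined by its values at the free coordinates, and these can be chosen arbitrarily. For $I\in H(J)$, the $I$-part of a solution is determined by the $I$-parts of these values.

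An \emph{instruction for} $\alpha\in\Omega_n$ is a possible next instruction $c_n$. Given such a $c$ and $m>n$, let $\ins c$ be the set of extensions of $\alpha$ in $\Omega_m$ in which $c_n=c$ and the later instructions bind exactly the coordinates $i$ with $n<i<m$. Let $U_k$ be the set of states in which no instruction $c_s$ with $s\geq k$ binds a coordinate $<k$. Thus $\ins\emptyset\subseteq U_n$.

Let $w_n$ be the sum of $n+2$, $|V_n|$, and the number of triples $(\alpha,c,\eta)$ with $\alpha\in\Omega_n$, $c$ an instruction for $\alpha$, and $\eta\in\Theta^{n+1}$. It depends only on $N_0,\dots,N_{n-1}$. Put $R_0(n)=\mathrm{Ack}(w_n)$, where $\mathrm{Ack}$ is the diagonal Ackermann function, and $N_n=(R_0(n)+1)^2$. A \emph{rate} is a computable $r:\omega\to\omega$ such that $r(n)\leq N_n$ and, for each primitive recursive $f$, $r(n)\geq f(w_n)$ for all large $n$. Rates are eventually nondecreasing, because $N_n\leq w_{n+1}$. If $R$ is a rate and $f$ is primitive recursive then there is a rate $r$ with $f(r(n))\leq R(n)$ for large $n$: assume $f$ strictly increasing and take $r(n)$ maximal. Inequalities between rates are always meant for large $n$. The bound implicit in ``large'' depends only on the condition and the rates under discussion.

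A \emph{submeasure} on a finite set is a monotone subadditive function $\mu$ from its subsets to the nonnegative rationals with $\mu(\emptyset)=0$. If $\mu$ is a submeasure on $X$ and $\nu_x$, $x\in X$, are submeasures on another set, their \emph{composition} is
$$
(\mu*\nu)(E)=\max_{\emptyset\neq X'\subseteq X}\min\big(\mu(X'),\min_{x\in X'}\nu_x(E)\big).
$$
It is characterized by the equivalence, for all $t\geq0$,
\begin{equation}\label{comp}
(\mu*\nu)(E)>t\iff\mu\{x:\nu_x(E)>t\}>t.
\end{equation}
It follows that $\mu*\nu$ is a submeasure and that composition is monotone and associative. We use (\ref{comp}) constantly, mostly without mention.

A \emph{marking} is a computable map $\Lambda$ that assigns to each state $\alpha$, from some height on, a set of its leaves, such that if $\beta$ extends $\alpha$ then every marked leaf of $\beta$ extends a marked leaf of $\alpha$. Let $\Lambda(A)$ be the set of paths $X$ of $T(A)$ with $X\res n\in\Lambda(A\res n)$ for all large $n$. These are the paths that we give up. A set $E\subseteq V_m$ is \emph{full} for $\alpha$ if it contains all extensions in $V_m$ of marked leaves of $\alpha$. It is then also full for the extensions of $\alpha$ of height $\leq m$. We write $[E]$ for the set of states in $\Omega_m$ all of whose leaves are in $E$.

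\begin{definition}
Let $n<m$ and $r\geq1$. A \emph{gauge of norm $r$} from $n$ to $m$ is a family $\phi$ of submeasures $\phi_\tau$ on $V_m$, $\tau\in V_n$, such that $\phi_\tau$ vanishes outside the extensions of $\tau$ and $\phi_\tau(V_m)>r$.

An \emph{$r$-block} consists of such a gauge and submeasures $\psi_\alpha$ on $\Omega_m$, $\alpha\in\Omega_n$, where $\psi_\alpha$ vanishes outside the extensions of $\alpha$ and is at most $1$ on singletons. We require, for all $\alpha$, all $E$ full for $\alpha$, and $0\leq t\leq r-1$:
\begin{itemize}
\item[(B1)] If $\phi_\tau(E)>t+1$ for all leaves $\tau$ of $\alpha$, then $\psi_\alpha([E]\cap\ins c)>t$ for every instruction $c$ for $\alpha$.
\item[(B2)] If $\phi_\tau(V_m\setminus E)\leq t$ for all leaves $\tau$ of $\alpha$, then $\psi_\alpha(\Omega_m\setminus[E])\leq t$.
\end{itemize}
\end{definition}

A block remains a block when the marking is enlarged.

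\begin{lemma}
The composition of two consecutive $r$-blocks $(\phi,\psi)$ and $(\phi',\psi')$ is an $r$-block.
\end{lemma}
\begin{proof}
For (B1), the set $W=\{\xi:\phi'_\xi(E)>t+1\}$ is full for $\alpha$, so $\psi_\alpha([W]\cap\ins c)>t$. Apply (B1) of the second block to each $\beta\in[W]\cap\ins c$, with an instruction that binds just the coordinate equal to the height of $\beta$. For (B2), apply (B2) twice, using $W=\{\xi:\phi'_\xi(V_m\setminus E)\leq t\}$. The other requirements are immediate from~(\ref{comp}).
\end{proof}

Given consecutive blocks, we write $\phi^{n,m}$ and $\psi^{n,m}$ for the compositions from $n$ to $m$, and omit the superscripts when they are clear. By convention $\phi^{n,n}_\tau(E)$ is $\infty$ if $\tau\in E$ and $0$ otherwise, and similarly for $\psi^{n,n}$.

Suppose that submeasures $\psi_\alpha$ are given and that $\phi$ is any gauge. A set $Q$ of states is \emph{$(\phi,r)$-dense above $\alpha$} if $\psi_\alpha(Q\cap[E])>r$ whenever $E$ is full for $\alpha$ and $\phi_\tau(E)>1$ for all leaves $\tau$ of $\alpha$. Density is preserved when $\phi$ or $r$ is decreased.

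\begin{lemma}\label{dense}
\begin{enumerate}
\item In an $(r+1)^2$-block, the gauge $\phi/(r+1)$ has norm $r$ and every $\ins c$ is $(\phi/(r+1),r)$-dense.
\item Let $\phi,\phi'$ be consecutive gauges of norm $r$. If $Q$ is $(\phi,r)$-dense above $\alpha$ and $Q'$ is $(\phi',r)$-dense above every extension of $\alpha$ in $Q$, then $Q'$ is $(\phi*\phi',r)$-dense above $\alpha$.
\item Let $\phi$ have norm $r$, let each $\psi_\alpha$ vanish outside the extensions of $\alpha$ and be at most $1$ on singletons, and let $\ins c$ be $(\phi,r)$-dense above $\alpha$ for all $\alpha,c$. Put
\begin{equation}\label{normal}
\bar\psi_\alpha(Q)=\min_F\Big(\psi_\alpha(Q\cap[F])+\max_\tau\phi_\tau(V_m\setminus F)\Big),
\end{equation}
where $F$ ranges over the sets full for $\alpha$ and $\tau$ over the leaves of $\alpha$. Then $\bar\psi\leq\psi$ and $(\phi,\bar\psi)$ is an $r$-block.
\end{enumerate}
\end{lemma}
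\begin{proof}
Item 1 is (B1). For item 2 use the full set $\{\xi:\phi'_\xi(E)>1\}$. In item~3, $\bar\psi_\alpha$ is subadditive because $[F\cap F']=[F]\cap[F']$. Taking $F=V_m$ gives $\bar\psi\leq\psi$, and taking $F=E$ gives (B2). For (B1), if the second summand is at most $t$ then $\phi_\tau(E\cap F)>1$ for all leaves $\tau$, so the first summand exceeds $r$.
\end{proof}

\begin{lemma}\label{halving}
Let $\phi$ have norm $(q+1)^2$, where $q\geq1$, and let $Q$ be $(\phi,(q+1)^2)$-dense above $\alpha$. Call $Q'$ \emph{heavy} if $Q\cap Q'$ is $(\phi/q,q)$-dense above $\alpha$. For every $Q'$ there is a gauge $\phi'\leq\phi$ of norm $q$, differing from $\phi$ only at leaves of $\alpha$, such that $Q\cap Q'$ is $(\phi',q)$-dense if $Q'$ is heavy, and $Q\setminus Q'$ is $(\phi',q+1)$-dense otherwise.
\end{lemma}
\begin{proof}
In the first case divide $\phi_\tau$ by $q$ at the leaves of $\alpha$. In the second there is a full $E$ with $\phi_\tau(E)>q$ at the leaves and $\psi_\alpha(Q\cap Q'\cap[E])\leq q$. At the leaves put $\phi'_\tau(F)=\phi_\tau(F\cap E)$, and note that $(q+1)^2-q\geq q+1$.
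\end{proof}

We call this a \emph{halving step}. If a dense set is partitioned into $k$ pieces, then at most $k$ halving steps make one of the pieces dense.

The next lemma turns sets that are merely large above every state into dense sets. Entering such a set may force all paths to reveal information. The idea is that a long enough stretch contains an interval in which this does no harm.

\begin{lemma}\label{hiding}
Let $r\geq2^n$ be an integer, let $n=k_0<\dots<k_{r^2}=m$, and let $(r+1)^2$-blocks from $k_j$ to $k_{j+1}$ be given. There is a gauge $\phi^\circ$ of norm $r$ from $n$ to $m$ with the following property. Suppose that $\alpha\in\Omega_n$, that $D$ is closed under extensions, and that
$$
\psi_\beta^{k_j,k_{j+1}}(D\cap U_{k_j})>r(r+2)
$$
for all $j<r^2$ and all $\beta\in\Omega_{k_j}\cap U_n$ extending $\alpha$. Then $D\cap U_n$ is $(\phi^\circ,r)$-dense above $\alpha$.
\end{lemma}
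\begin{proof}
For $E\subseteq V_m$ put
\begin{align*}
W_j(E)&=\{\xi\in V_{k_j}:\phi^{k_j,m}_\xi(E)>r+1\},\\
F_j(E)&=\{\xi\in V_{k_j}:\phi^{k_j,k_{j+1}}_\xi(V_{k_{j+1}}\setminus W_{j+1}(E))\leq r(r+1)\}.
\end{align*}
Say that $j<r^2$ is \emph{safe} for $(\tau,E)$ if $\phi^{n,k_j}_\tau(F_j(E))>r+1$, and that $E$ is \emph{thin} at $\tau$ if at least $r$ indices are unsafe. Let $\phi^\circ_\tau(E)$ be the least number of sets thin at $\tau$ that cover the extensions of $\tau$ in $E$, or $r+1$ if $r$ such sets do not suffice. This is a submeasure.

We check that the norm is $r$. Let $E_1,\dots,E_r$ be thin at $\tau$, and choose distinct indices $j(i)$ unsafe for $(\tau,E_i)$. We construct nodes $\tau=\xi_0\subset\xi_1\subset\cdots$, with $\xi_j\in V_{k_j}$, such that for every $i$
$$
\phi^{k_j,k_{j(i)}}_{\xi_j}(F_{j(i)}(E_i))\leq r+1\ \text{ if }j\leq j(i),\qquad \xi_j\notin W_j(E_i)\ \text{ if }j>j(i).
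$$
Given $\xi_j$, each $i$ with $j(i)\neq j$ excludes a set of choices for $\xi_{j+1}$ of $\phi_{\xi_j}$-value at most $r+1$. If $j=j(i)$ then $\xi_j\notin F_j(E_i)$, so the choices acceptable to this $i$ have value greater than $r(r+1)$. If there is no such $i$, the set of all choices has value greater than $r(r+1)$. So $\xi_{j+1}$ exists. The last node lies in no $E_i$.

Now let $E$ be full for $\alpha$ with $\phi^\circ_\tau(E)>1$ at all leaves. Then $E$ is not thin at any of the $2^n\leq r$ leaves, so some $j$ is safe for all of them. The sets $F_j(E)$ and $W_{j+1}(E)$ are full for $\alpha$. By (B1), $\psi^{n,k_j}_\alpha([F_j(E)]\cap U_n)>r$. For each extension $\beta$ of $\alpha$ in this set, (B2) and the hypothesis give
$$
\psi_\beta^{k_j,k_{j+1}}\big(D\cap U_n\cap[W_{j+1}(E)]\big)>r(r+2)-r(r+1)=r.
$$
For each extension $\delta$ of $\beta$ in the latter set, (B1) gives $\psi^{k_{j+1},m}_\delta(D\cap U_n\cap[E])>r$. Now apply~(\ref{comp}).
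\end{proof}

\section{The forcing conditions}

\begin{definition}
A \emph{condition} $p$ consists of
\begin{itemize}
\item a computable sequence of \emph{cuts} $n_0<n_1<\cdots$ and a \emph{stem} $\gamma\in\Omega_{n_0}$,
\item a marking defined from height $n_0$ on, a rate $R$, and a computable sequence of $R(n_j)$-blocks from $n_j$ to $n_{j+1}$,
\item a computable \emph{bad set} $B$ of states, closed under extensions, and an integer $t\geq1$,
\end{itemize}
such that $t+1\leq R(n_j)$ for all $j$, and $\psi_\gamma(B\cap U_{n_0})\leq t$. Here and below, when $D$ contains states of unbounded height, $\psi_\alpha(D)$ is the supremum of $\psi^{n,m}_\alpha(D)$ over all cuts $m\geq n$, where $n$ is the height of $\alpha$. We use $\phi_\tau$ in the same way.
\end{definition}

A state $\alpha$ whose height is a cut is \emph{good} if it extends $\gamma$, lies in $U_{n_0}$, and $\psi_{\alpha\res n}(B\cap U_{n_0})\leq t$ for all cuts $n$ up to its height. Good states are not in $B$. Let $[p]$ be the $\Pi^0_1$ class of all $A$ such that $A\res n$ is good for every cut $n$. A condition $p'$ \emph{extends} $p$ if $[p']\subseteq[p]$ and the stem of $p'$ extends that of $p$. Extensions keep the marking unless we say otherwise.

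\begin{lemma}\label{good}
Let $\alpha\in\Omega_n$ be good and let $m>n$ be a cut. Every $Q\subseteq U_{n_0}$ with $\psi^{n,m}_\alpha(Q)>t$ contains a good extension of $\alpha$ of height $m$. In particular this holds for $Q=\ins c$ if $c$ binds only coordinates $\geq n_0$, and hence $[p]\neq\emptyset$.
\end{lemma}
\begin{proof}
If $\psi_\beta(B\cap U_{n_0})>t$ is witnessed at some cut, then by (B1) with the empty instruction it is witnessed at all later cuts. So if $m$ is the cut following $n$, one cut witnesses this for all the extensions $\beta\in\Omega_m\cap U_{n_0}$ of $\alpha$ that are not good. By (\ref{comp}) these form a set of $\psi^{n,m}_\alpha$-value at most $t$. By induction and (\ref{comp}) the same bound holds for every cut $m$.
\end{proof}

Failure of goodness is a $\Sigma^0_1$ property. Add to $B$ every state for which a search of as many steps as its height finds an initial segment, at a cut, that is not good. By the bound just proved, this gives a condition with the same good states. We always assume that this has been done. Then all sufficiently long extensions of a state that is not good lie in $B$. Consequently every condition with a stem of height $\geq n_0$ and a bad set containing $B$ extends $p$. In particular, any good state can be made the stem, with the same blocks and the same $t$.

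\begin{lemma}\label{refine}
Let $r$ be a rate. Suppose that for every large cut $n$ of $p$ we can compute a cut $m>n$, a gauge $\phi'$ of norm $r(n)$, submeasures $\psi'_\alpha\leq\psi^{n,m}_\alpha$, and a set $Q_n\subseteq\Omega_m$, such that with respect to $\psi'$ the set $Q_n\cap\ins c$ is $(\phi',r(n))$-dense above $\alpha$ for all $\alpha$ and $c$. Then $p$ has an extension $p'$ whose blocks run between such pairs $n,m$, with submeasures on states at most $\psi'$, and such that $A\res m\in Q_n$ for all these blocks and all $A\in[p']$.
\end{lemma}
\begin{proof}
Take a good state at a large cut as the stem and iterate the map $n\mapsto m$. Obtain the blocks by applying Lemma~\ref{dense}(3) to $\psi'_\alpha(\,\cdot\,\cap Q_n)$. The new compositions are bounded by the old ones, so the bound on $B$ persists. The states that miss $Q_n$ in one of the blocks form a set of value $0$ above the stem. Add them to $B$.
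\end{proof}

Fix a rate $r$ with $2(r+1)^2\leq R$ and write $b(n)=r(n)(r(n)+2)$. Let $D$ be closed under extensions, and let the height $n$ of $\beta$ be a large cut. We call $D$ \emph{thick above $\beta$} if $\psi_\beta(D\cap U_n)>b(n)$. As before, if a cut witnesses this then so do all later cuts.

\begin{lemma}\label{padding}
Let $\mathcal F$ be a family of sets closed under extensions. Suppose that for each large cut $k$, some cut witnesses that all $D\in\mathcal F$ are thick above all $\beta\in\Omega_k$. Then for each large cut $n$ there are a cut $m$ and a gauge $\phi'$ of norm $r(n)$ such that $D\cap\ins c$ is $(\phi',r(n))$-dense above $\alpha$ for all $D\in\mathcal F$, $\alpha\in\Omega_n$ and $c$.
\end{lemma}
\begin{proof}
Concatenate three stretches by Lemma~\ref{dense}(1,2). The first is the block from $n$ to the next cut $n'$, used with the instruction $c$. The second is given by Lemma~\ref{hiding} with parameter $r(n')$. The third is one more block, used with an instruction that binds all available free coordinates $>n$.
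\end{proof}

\begin{lemma}\label{fusion}
Let $D_0\supseteq D_1\supseteq\cdots$ be uniformly computable and closed under extensions. Suppose that for each $i$, every extension of $p$ has an extension with stem in $D_i$. Then there are an extension $p'$ and a computable $g$ with $A\res g(i)\in D_i$ for all $i$ and all $A\in[p']$.
\end{lemma}
\begin{proof}
If $B\cup D_i$ were not thick above some $\beta$ at a large cut $n$, then stem $\beta$, bad set $B\cup D_i$ and bound $b(n)$ would give an extension contradicting the hypothesis. So we can apply Lemmas~\ref{padding} and~\ref{refine} with $Q_n=(B\cup D_n)\cap\Omega_m$. The required objects are finite and their properties are decidable, so they can be found by search.
\end{proof}

A condition $p$ \emph{kills $\Phi$ at $\tau$} if $\Phi^X\neq A$ for all $A\in[p]$ and all paths $X\supset\tau$ of $T(A)$.

\begin{lemma}\label{kill}
Let $\tau$ be a node of the stem of $p$ with no marked leaf above it, and let $\Phi$ be a functional. Some extension of $p$, whose blocks are a tail of those of $p$, kills $\Phi$ at $\tau$.
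\end{lemma}
\begin{proof}
By lengthening the stem and treating the two successors of $\tau$ in turn, we may assume that the stem $\gamma$ has an unmarked leaf $\tau'$ that is not above $\tau$. We may also assume that its height $n$ is so large that $R\geq l+t+1$ at all cuts, where $l=2^n(t+2)$. Let $n'$ be the next cut.

Singletons have $\phi^{n,n'}_{\tau'}$-value at most $1$, for otherwise (B1) would give a state with only one leaf above $\tau'$. So we can choose disjoint sets $E_i\subseteq V_{n'}$, $i<2^n$, with $t+1<\phi_{\tau'}(E_i)\leq t+2$. Let $C_i$ be the set of nodes $\xi$ such that $\Phi^\xi(n')$ converges within $|\xi|$ steps to an extension of $\gamma$ in $\Omega_{n'}$ whose leaves above $\tau'$ lie in $E_i$. Put $C=\bigcup_iC_i$.

Call a leaf $\xi\supseteq\tau$ of $\gamma$ \emph{active} if $\phi_\xi(C)>l$. Take a cut $m\geq n'$ witnessing this for all active $\xi$, and choose $i(\xi)$ with $\phi^{n,m}_\xi(C_{i(\xi)})>t+1$. Choose $i<2^n$ different from all $i(\xi)$. Define $E\subseteq V_m$ as follows.
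\begin{itemize}
\item Above an active $\xi$ take $C_{i(\xi)}$.
\item Above an inactive $\xi\supseteq\tau$ take the nodes $\xi'$ with $\phi_{\xi'}(C)\leq l$. The omitted nodes have $\phi_\xi$-value at most $l$.
\item Above $\tau'$ take the extensions of members of $E_i$.
\item Elsewhere take all nodes.
\end{itemize}
By (B1) and Lemma~\ref{good} there is a good $\gamma'\in[E]$. Let $B'$ be the set of states that have a leaf in $C$ above an inactive $\xi\supseteq\tau$. By (B2), $\psi_{\gamma'}(B')\leq l$. Take stem $\gamma'$, bad set $B\cup B'$ and bound $t+l$. For $A$ in this condition, a path $X\supset\tau$ with $\Phi^X=A$ would meet $C_i$. But a path through an active $\xi$ meets $C_{i(\xi)}$ and hence not $C_i$, and a path through an inactive $\xi$ avoids $C$.
\end{proof}

\section{The degrees of the members of $K(A)$}\label{classes}

A \emph{cone} of $p$ is an initial segment $\sigma$ of a member of $K(\gamma)$, where $\gamma$ is the stem. Since members of $[p]$ bind no further coordinates below the height of $\gamma$, a cone of $p$ is a cone of every extension. We write $[p,\sigma]$ for the nonempty $\Pi^0_1$ class of pairs $(A,Y)$ with $A\in[p]$ and $\sigma\subset Y\in K(A)$. For a functional $\Gamma$ on such pairs, $\Gamma(\alpha,\eta)$ is the finite output obtained from $\alpha$ and $\eta$ in $|\eta|$ steps. The \emph{agreement set} of two sequences of equal length is
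$$
\mathrm{ag}(\eta,\eta')=\{x\in J:\eta^{(x]}=\eta'^{(x]}\}\in H(J).
$$
A good state $\beta$ is \emph{tight} if all its coordinates $\geq n_0$ are bound. Then every member of $K(\gamma)$ has exactly one extension in $K(\beta)$, and passing to these extensions preserves agreement sets.

\begin{lemma}\label{pin}
Let $\delta$ be good, and let $\zeta,\zeta'\in K(\delta)$ have the same agreement set as $\eta=\zeta\res n_0$ and $\eta'=\zeta'\res n_0$. Then $\delta$ has a tight extension in which the extensions of $\eta$ and $\eta'$ extend $\zeta$ and $\zeta'$ respectively.
\end{lemma}
\begin{proof}
Bind every free coordinate $i$ with $n_0\leq i<|\zeta|$ by
$$
u_i(\theta)(x)=\begin{cases}\zeta(i)(x)&\text{if }\theta^{(x]}\text{ extends }\eta^{(x]},\\ \zeta'(i)(x)&\text{otherwise,}\end{cases}
$$
and bind coordinate $|\zeta|$ to a constant. Both $\zeta$ and $\zeta'$ satisfy the displayed equations. Apply Lemma~\ref{good} to this instruction.
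\end{proof}

\begin{lemma}\label{hif}
Given $p$, a cone $\sigma$ and a functional $\Phi$, there are an extension $p'$ and a cone $\sigma'\supseteq\sigma$ of $p'$ such that on $[p',\sigma']$ either $\Phi^{A,Y}$ is always partial, or it is always total and computably bounded.
\end{lemma}
\begin{proof}
Suppose that the first alternative cannot be achieved. Let $D_i$ consist of the states $\alpha$ of height $\geq|\sigma|$ such that $\Phi(\alpha,\zeta)$ has length $>i$ for all $\zeta\in K(\alpha)$ extending $\sigma$. Given an extension of $p$, treat the solutions $\eta\supseteq\sigma$ of its stem one at a time. For each, find a pair $(A,Y)$ in the current condition with $Y\supset\eta$ on which $\Phi$ is total, apply Lemma~\ref{pin} to long initial segments with $\zeta=\zeta'$, and make the resulting tight state the stem. The last stem lies in $D_i$. Now Lemma~\ref{fusion} gives the second alternative.
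\end{proof}

Let $\Gamma$ be total and $I\in H(J)$. We say that $\Gamma(A,\cdot)$ \emph{factors through $I$ above $\sigma$} if $\Gamma(A,Y)=\Gamma(A,Y')$ for all $Y,Y'\in K(A)$ extending $\sigma$ with $Y^I=Y'^I$. By compactness, $\Gamma(A,Y)\leq_TA\oplus Y^I$ for these $Y$. If it factors through both $I$ and $I'$ then it factors through $I\cap I'$. Indeed, suppose that $Y,Y'$ agree on $I\cap I'$. At the free coordinates take the $I$-components from $Y$ and the others from $Y'$. The resulting solution extends $\sigma$, agrees with $Y$ on $I$, and agrees with $Y'$ on $I'$.

\begin{lemma}\label{separate}
Let $\Gamma,\Gamma'$ be total and $\eta,\eta'\in K(\gamma)$. Either $\Gamma(A,\cdot)$ factors through $\mathrm{ag}(\eta,\eta')$ above $\eta$ for all $A\in[p]$, or there is a tight $\beta$ such that $\Gamma(\beta,\zeta)$ and $\Gamma'(\beta,\zeta')$ are incomparable for the extensions $\zeta,\zeta'\in K(\beta)$ of $\eta,\eta'$.
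\end{lemma}
\begin{proof}
Let $A$ and $Y_0,Y_1\supset\eta$ refute the first alternative. Let $Y'\in K(A)$ extend $\eta'$ and copy $Y_0$ at the free coordinates $\geq n_0$. All three agree on $\mathrm{ag}(\eta,\eta')$, and $\Gamma'(A,Y')\neq\Gamma(A,Y_i)$ for some $i$. Apply Lemma~\ref{pin} to long initial segments of $A$, $Y_i$ and $Y'$.
\end{proof}

\begin{lemma}\label{canonical}
Given $p$, a cone $\sigma$ and a total $\Gamma$, there are an extension $p'$, a cone $\sigma'\supseteq\sigma$ of $p'$, and $I\in H(J)$ such that for all $(A,Y)\in[p',\sigma']$:
\begin{enumerate}
\item $A\oplus\Gamma(A,Y)\equiv_TA\oplus Y^I$.
\item $\Gamma(A,Y^{I'})\neq Y^{\{x\}}$ whenever $I'\in H(J)$ and $x\notin I'$. (Here $Y^{I'}$ is padded with zeros.)
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $I$ minimal such that, for some extension and some cone $\sigma'\supseteq\sigma$ of it, $\Gamma(A,\cdot)$ factors through $I$ above $\sigma'$ for all $A$ in that extension. Pass to this extension. Let $D_i$ consist of the states $\alpha$ of height $\geq\max(i,|\sigma'|)$ such that $\Gamma(\alpha,\zeta)$ and $\Gamma(\alpha,\zeta')$ are incomparable whenever $\zeta,\zeta'\in K(\alpha)$ extend $\sigma'$ and $\zeta^I\res i\neq\zeta'^I\res i$.

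In any further extension, lengthen the stem beyond $i$ and apply Lemma~\ref{separate} to the relevant pairs $\eta,\eta'$ in turn. Its first alternative never holds, since $I\cap\mathrm{ag}(\eta,\eta')$ would contradict the minimality of $I$. We thus reach a stem in $D_i$. By Lemma~\ref{fusion} we may assume that $\Gamma(A,Y)$ determines $Y^I$ among the solutions extending $\sigma'$. Item~1 follows by compactness.

For item~2, treat the pairs $I',x$ in turn. Extend the stem within $\ins\emptyset$, which creates a coordinate $i\geq|\sigma'|$ that remains free. Take $A$ in the condition and two solutions extending $\sigma'$ whose free values differ only in component $x$ of coordinate $i$. They agree on $I'$, so one of them, $Y$, has $\Gamma(A,Y^{I'})(i)\neq Y(i)(x)$. Take long initial segments of $A$ and $Y$ as the new stem and cone.
\end{proof}

\section{Coding the generic}\label{coding}

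This section is devoted to the proof of the following proposition.

\begin{proposition}\label{code}
Let $p$ be a condition with marking $\Lambda$ whose stem has an unmarked leaf, let $\sigma$ be a cone, $\Gamma$ a total functional, and $e\in\omega$. There are an extension $p'$, with a marking $\Lambda'\supseteq\Lambda$, and a cone $\sigma'\supseteq\sigma$ of $p'$ such that for all $(A,Y)\in[p',\sigma']$, $\Gamma(A,Y)$ is computable or computes $A$. The stem of $p'$ has an unmarked leaf. If new marks are added, then:
\begin{itemize}
\item[\rm(a)] They all extend one node, at which $p'$ kills $\Phi_0,\dots,\Phi_e$.
\item[\rm(b)] There is a functional $Z$ such that $Z(A,Y)$ is a path of $T(A)$ for all $(A,Y)\in[p',\sigma']$, and for $A\in[p']$ every member of $\Lambda'(A)\setminus\Lambda(A)$ has this form. If $\Gamma$ does not consult $Y$, then neither does $Z$.
\end{itemize}
\end{proposition}

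The \emph{candidates} of a state $\alpha$ are the members of $K(\alpha)$ that extend the current cone. If $\Gamma$ does not consult $Y$, we instead give every state a single dummy candidate. The proof below then applies verbatim, with arbitrary constants wherever coordinates are bound so as to follow a candidate, and the resulting $Z$ does not depend on $Y$.

It is convenient to modify $\Gamma$ on the bad set $B$ of the given condition. Put $o(\alpha,\eta)=\Gamma(\alpha,\eta)$ if $\alpha\notin B$. If $\alpha\in B$ has height $n$, let $o(\alpha,\eta)$ be $o(\alpha\res(n-1),\eta\res(n-1))$ followed by a binary code for $\alpha$ whose length depends only on $n$. This \emph{output} map is fixed for the rest of the section. It is computable and monotone, and it agrees with $\Gamma$ along $[p]$. By compactness the lengths of outputs tend to infinity uniformly.

\begin{lemma}\label{atomless}
Either $\Gamma$ has a constant computable value on $[p',\sigma']$ for some extension $p'$ and cone $\sigma'\supseteq\sigma$, or $p$ has an extension each of whose blocks satisfies, for all $\alpha$ and all $\rho\in2^\omega$,
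\begin{equation}\label{noatom}
\psi_\alpha\{\beta:o(\beta,\zeta)\subset\rho\text{ for some candidate $\zeta$ of }\beta\}\leq1.
\end{equation}
\end{lemma}
\begin{proof}
Let $n$ be a large cut and $\eta$ a candidate of $\beta\in\Omega_n$. Let $D(\eta,\rho)$ be the set of states of height $\geq n$ with no candidate extending $\eta$ whose output is an initial segment of $\rho$. The $\rho$ for which $D(\eta,\rho)$ is not thick above $\beta$ form a $\Pi^0_1$ class.

Suppose that for some $\beta,\eta$ this class is nonempty. If $c$ binds just coordinate $n$, then in each state of $\ins c$ the string $\eta$ has a unique extension. So for $\rho\neq\rho'$ and a late enough cut, $\ins c\subseteq D(\eta,\rho)\cup D(\eta,\rho')$. As $\psi_\beta(\ins c)>2b(n)$, the class has just one member $\rho$, which is therefore computable.

Next, $B$ is not thick above $\beta$. To see this, let $\delta\in B\cap U_n$ extend $\beta$ and end at a cut, and let $c$ be an instruction for $\delta$ that binds all available free coordinates $\geq n$. In distinct members of $\ins c$ the extensions of $\eta$ have incomparable outputs, so at most one member is outside $D(\eta,\rho)$. Hence thickness of $B$ would imply thickness of $D(\eta,\rho)$.

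So we have an extension $p'$ with stem $\beta$, bad set $B\cup D(\eta,\rho)$ and bound $2b(n)$. On $[p',\eta]$ we have $\Gamma(A,Y)=\rho$, since otherwise Lemma~\ref{pin} would give a good state in $D(\eta,\rho)$.

Now suppose that all these classes are empty. By compactness, for each $\beta$ and $\eta$ one cut witnesses thickness for all $\rho$. For finite $F\subseteq2^\omega$ let $D_F$ be the set of states none of whose candidates has an output that is an initial segment of a member of $F$. Then $D_F$ is thick above every $\beta\in\Omega_n$, with a witness depending only on $n$ and $|F|$. Namely, treat the pairs $(\eta,\rho)$ in succession. After each pair use one block to bind all free coordinates $\geq n$, so that the next $\eta$ has a unique extension to which thickness can be applied.

Apply Lemma~\ref{padding} at $n$ to the sets $D_F$ with $|F|\leq r(n)$, and put
$$
\psi'_\alpha(Q)=\min_F\big(|F|+\psi^{n,m}_\alpha(Q\cap D_F)\big).
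$$
This is a submeasure below $\psi^{n,m}_\alpha$. It satisfies (\ref{noatom}), and every $\ins c$ is $(\phi',r(n))$-dense with respect to it. Only finitely many bits of the members of $F$ matter at height $m$, so everything can be found by search. Apply Lemma~\ref{refine} with $Q_n=\Omega_m$.
\end{proof}

From now on we assume that $p$ satisfies (\ref{noatom}). A \emph{reader} is a map on $2^\omega$ that depends on finitely many bits. We say that it \emph{reads $z$} from a string if it has the value $z$ on all extensions of that string.

\begin{definition}
A condition \emph{can steer} if there is a rate $r$ such that for every large cut $n$ and every $\kappa$ with $1\leq\kappa\leq r(n)$ there are a cut $m>n$, a gauge $\phi'$ of norm $r(n)$ and a reader $d:2^\omega\to\kappa$ with the following property. For all $\alpha\in\Omega_n$ the set $U_n$ is $(\phi',r(n))$-dense above $\alpha$, and so is, for each candidate $\eta$ of $\alpha$ and each $z<\kappa$, the set $Q(\eta,z)$ of all $\delta\in\Omega_m\cap U_n$ such that either $\delta\in B$ or $d$ reads $z$ from $o(\delta,\zeta)$ for some candidate $\zeta\supseteq\eta$ of $\delta$.
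\end{definition}

\begin{lemma}\label{steer}
A condition that can steer has an extension $p'$ such that $\Gamma(A,Y)\geq_TA$ for all $(A,Y)\in[p',\sigma]$, where $\sigma$ is the current cone.
\end{lemma}
\begin{proof}
We may assume $(r+1)^2\leq R$. Let $n$ be a large cut, $w=w_n$ and $\kappa=w^3+1$. Concatenate the following: one block; then $w$ steering stretches with readers $d_1,\dots,d_w$ into $\kappa$, each followed by one block; and finally enough blocks to make all outputs as long as the readers require. The \emph{view} of such an output is the tuple of values of $d_1,\dots,d_w$. Let $\phi'$ be the composed gauge of Lemma~\ref{dense}(1,2).

Fix $\alpha\in\Omega_n$, an instruction $c$, and $z<\kappa$. Let $Q_{\alpha,c,z}$ be the set of $\delta\in\ins c$ such that either $\delta\in B$ or $z$ occurs in the view of every candidate of $\delta$. This set is $(\phi',r(n))$-dense above $\alpha$. Indeed, use $c$ in the first block, after which there are at most $w$ candidates. In the $i$-th stretch steer an extension $\zeta$ of the $i$-th candidate to the value $z$. In the following block bind all free coordinates $>n$ to constants, following $\zeta$ where it is defined. If there is no $i$-th candidate just stay in the appropriate set $U_k$, and if there is no $\zeta$ use arbitrary constants. In the final blocks bind all new coordinates.

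By halving steps, whose number is primitive recursive in $w$, we shrink each $Q_{\alpha,c,z}$ so that either it is contained in $B$, or it is disjoint from $B$ and all its members have the same set of views. The sets remain dense for a common smaller gauge and a smaller rate. Go through the at most $w$ pairs $(\alpha,c)$. For each, choose a value $z(\alpha,c)$ that occurs in none of the views attached to earlier pairs, and attach to $(\alpha,c)$ the views of $Q_{\alpha,c,z(\alpha,c)}$, unless this set is contained in $B$. At most $w^3$ values are ever excluded, and no view is attached to two pairs.

All of this can be found by search. Apply Lemma~\ref{refine} with $Q_n$ the union of the chosen sets. For each block of the resulting condition, starting at $n$ say, the view of $\Gamma(A,Y)$ determines $A\res n$.
\end{proof}

It remains to find a condition that can steer. We first locate, in each block, a leaf on which the output depends. A \emph{source} of the block from $n$ to $m$ is a pair $\pi=(\alpha,c)$ of a state in $\Omega_n$ and an instruction for it. Its \emph{candidates} are the strings $\eta\supseteq\sigma$ of length $n+1$ that satisfy the equations of $\alpha$ and $c$. For $\beta\in\ins c$ such an $\eta$ has a unique extension in $K(\beta)$, whose output we also denote by $o(\beta,\eta)$.

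\begin{definition}
A \emph{grid} with $M$ \emph{options} and \emph{strength} $q$ consists of gauges $\phi^u$, $u<M$, of norm $q$, sets $D_{\pi,v}\subseteq\ins c$ for all sources $\pi=(\alpha,c)$ and all $v:V_n\to M$, and for each candidate $\eta$ of $\pi$ a leaf $s(\pi,\eta)$ of $\alpha$, called its \emph{controller}, such that:
\begin{itemize}
\item[(G1)] $D_{\pi,v}$ is $(\phi^v,q)$-dense above $\alpha$, where $\phi^v_\tau=\phi^{v(\tau)}_\tau$.
\item[(G2)] If $\beta\in D_{\pi,v}$, $\beta'\in D_{\pi',v'}$, and $o(\beta,\eta)$ and $o(\beta',\eta')$ are comparable, then $s(\pi,\eta)$ and $s(\pi',\eta')$ are the same node $s$, and $v(s)=v'(s)$.
\end{itemize}
We put $D_\pi=\bigcup_vD_{\pi,v}$.
\end{definition}

Options may be discarded and renumbered, separately for each $\tau$. By (G2) there is a reader $y$ that reads $v(s(\pi,\eta))$ from $o(\beta,\eta)$ whenever $\beta\in D_{\pi,v}$.

\begin{lemma}\label{grid}
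There is a primitive recursive $f$ such that the following hold for $q\geq w_n$.
\begin{enumerate}
\item An $f(q)$-block satisfying {\rm(\ref{noatom})} carries a grid with $q$ options and strength~$q$.
\item Given a grid with $f(q)$ options and strength $f(q)$, and a $q$-colouring of $\Omega_m$, there is a grid with $q$ options, strength $q$ and the same controllers, in which every $D_\pi$ is monochromatic.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Ad 1.} Let $M$ be large enough for the application of Ramsey's theorem below. Start with $M$ copies of the gauge from Lemma~\ref{dense}(1), and with $D_{\pi,v}=\ins c$. We shrink these by halving steps, preserving (G1), and keeping $D_{\pi,v}$ dependent only on the values of $v$ at the leaves of $\alpha$. The number of steps is primitive recursive in $M$ and $w_n$. In particular it does not depend on $m$.

Let $l$ exceed the lengths of all outputs at height $m$, and identify binary strings of length $l$ with the numbers $<2^l$ in lexicographic order. Given a triple $(\pi,\eta,v)$ and $z\leq2^l$, let $Q_{<z}$ (respectively $Q_{\geq z}$) be the set of $\beta\in\ins c$ such that all extensions of $o(\beta,\eta)$ of length $l$ are $<z$ (respectively $\geq z$). For $z\geq1$, the members of $\ins c$ outside $Q_{<z-1}\cup Q_{\geq z}$ have outputs that are initial segments of $z-1$. By (\ref{noatom}) they have value at most $1$. Hence, if $Q_{<z-1}$ is not heavy, one halving step makes $D_{\pi,v}\subseteq Q_{\geq z}$.

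Consider two triples with $v(\tau)\neq v'(\tau)$ for all $\tau$. Let $z$ be least such that $Q_{<z}$ is heavy for one of them, say the first. Then $1\leq z\leq2^l$. Halving steps for the two triples alter different submeasures. So we can simultaneously shrink the set of the first triple into its $Q_{<z}$ and that of the second into its $Q_{\geq z}$. Do this for all such pairs in turn. Then, for every triple and every $z$ that was used, shrink into $Q_{<z}$ if this is heavy, and into $Q_{\geq z}$ otherwise. Let $F(\pi,\eta,v)$ be the set of these $z$ with $D_{\pi,v}\subseteq Q_{<z}$. Triples with different values of $F$ have incomparable outputs, and the values are different whenever $v$ and $v'$ differ everywhere.

By the product Ramsey theorem we can retain $q\geq3$ options at each $\tau$ such that the truth of
\begin{equation}\label{Feq}
F(\pi,\eta,v)=F(\pi',\eta',v')
\end{equation}
depends only on $\pi,\eta,\pi',\eta'$ and on which of $<,=,>$ holds between $v(\tau)$ and $v'(\tau)$ for each $\tau$. Let $\Delta(\pi,\eta)$ be the set of $\tau$ such that changing $v(\tau)$ alone changes $F(\pi,\eta,v)$. By homogeneity this happens always or never. The set $\Delta(\pi,\eta)$ consists of leaves of $\alpha$, and it is nonempty because $F(\pi,\eta,\cdot)$ is not constant.

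Assume (\ref{Feq}) and let $\tau\in\Delta(\pi,\eta)$. If $v(\tau)<v'(\tau)$, then (\ref{Feq}) persists when $v'(\tau)$ is the largest option and $v(\tau)$ is any other option, contradicting $\tau\in\Delta(\pi,\eta)$. The reverse inequality is excluded in the same way. So $v(\tau)=v'(\tau)$. Also $\tau\in\Delta(\pi',\eta')$, since otherwise we could change $v'(\tau)$ and keep (\ref{Feq}). By symmetry $\Delta(\pi,\eta)=\Delta(\pi',\eta')$. Thus (G2) holds when $s(\pi,\eta)$ is the lexicographically least member of $\Delta(\pi,\eta)$.

\emph{Ad 2.} Make each $D_{\pi,v}$ monochromatic by halving steps. Then use the product Ramsey theorem to make the colours independent of $v$.
\end{proof}

Choose a rate $a$ that is small enough for what follows, and put
$$
M(n)=16a(n)^5\leq N_n,\qquad P(n)=2^{M(n)^3}.
$$
Apply Lemma~\ref{grid}(1) to all late blocks of $p$. This defines controllers at all large cuts. For the block from $n$ to $m$, colour $\beta\in\Omega_m$ by the set of all $(k,\eta,\tau)$, with $k\leq n$, $|\eta|=n+1$ and $\tau\in V_n$, for which the following holds:
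\begin{quote}
there are an instruction $c'$ for $\beta$ binding only coordinates $\geq k$ and a candidate $\eta'\supset\eta$ of $(\beta,c')$ with $s((\beta,c'),\eta')\supset\tau$.
\end{quote}
There are at most $2^{w_n^3}$ colours. By Lemma~\ref{grid}(2) we obtain a computable sequence of grids with $M(n)$ options and strength $a(n)P(n)$ in which every $D_\pi$ has a single colour. Call $(\pi,\eta)$ a \emph{$k$-switch} if this colour contains some $(k,\eta,\tau)$ with $\tau\neq s(\pi,\eta)$. A $k$-switch is a $k'$-switch for all $k'\leq k$.

We now mix the options. Writing $a,M,P$ for the values at $n$, let $\phi^*_\tau$ be the composition of $2a/M$ times the counting measure with the submeasures $\phi^u_\tau/P$. That is,
\begin{equation}\label{mix}
\phi^*_\tau(E)>t\iff\big|\{u<M:\phi^u_\tau(E)>tP\}\big|>\frac{tM}{2a}.
\end{equation}
This gauge has norm $a$, and by (G1) every $D_\pi$ is $(\phi^*,a)$-dense. Apply Lemma~\ref{dense}(3) to $\phi^*$ and the restrictions of the $\psi_\alpha$ to $\bigcup_\pi D_\pi$. This gives the \emph{mixed} $a$-block $(\phi^*,\psi^*)$, with $\psi^*\leq\psi$. Fix a rate $r$ with $2(r+1)^2\leq a$, and use it to define thickness for the mixed blocks.

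Let $\Sigma(k,\eta)$ be the set of states $\delta$ such that, for some cut $n\geq k$ below the height of $\delta$, the source $(\delta\res n,c_n)$ occurring in $\delta$ forms a $k$-switch with one of its candidates extending $\eta$. The next two lemmas cover the two possible cases. Together with Lemma~\ref{steer} they prove Proposition~\ref{code}.

\begin{lemma}
Suppose that for some large cut $k$, some $\beta\in\Omega_k$ and some candidate $\eta$ of $\beta$, the set $B\cup\Sigma(k,\eta)$ is not thick above $\beta$ for the mixed blocks. Then there are an extension and a cone $\sigma'\supseteq\sigma$ for which the extension can steer and the assertions about marks in Proposition~\ref{code} hold.
\end{lemma}
\begin{proof}
Let $p'$ have stem $\beta$, the mixed blocks, and bound $b(k)$. Its bad set consists of $B$, $\Sigma(k,\eta)$, and the states that leave $\bigcup_\pi D_\pi$ in one of its blocks. The last set has value $0$. Put $\sigma'=\eta$. For $(A,Y)\in[p',\sigma']$ there are no $k$-switches along $A$ and $Y$. So the controllers $s((A\res n,c_n),Y\res(n+1))$ at the cuts $n\geq k$ form an increasing sequence. Let $Z(A,Y)$ be their union.

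If $Z(A,Y)\in\Lambda(A)$ for all these pairs, we add no marks. Otherwise take $A,Y$ and $n\geq k$ such that $Z(A,Y)\res n$ is unmarked in $A\res n$, and put $\tau=Z(A,Y)\res(n+1)$. Replace the stem and $\sigma'$ by initial segments of $A$ and $Y$ so long that now $Z\supset\tau$ on all of $[p',\sigma']$. Kill $\Phi_0,\dots,\Phi_e$ at $\tau$ by Lemma~\ref{kill}, which does not alter the remaining blocks, and call the result $p'$ again.

For a state $\alpha$ and a candidate $\zeta\supseteq\sigma'$ of $\alpha$, form the list consisting of $\tau$ followed by the controllers $s((\alpha\res n,c_n),\zeta\res(n+1))$ at the cuts $n$ of $p'$ below the height of $\alpha$. Let $Z(\alpha,\zeta)$ be the last term of the longest increasing initial part of this list. Mark all leaves of $\alpha$ that extend some $Z(\alpha,\zeta)$. Since $Z$ is monotone, this defines a marking $\Lambda'$. It satisfies (a), and it satisfies (b) by K\"onig's lemma. The leaves above the sibling of $\tau$ remain unmarked.

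In either case, if $\alpha$ is good then the controller of every candidate of $(\alpha,\emptyset)$ is now marked. Indeed, by Lemma~\ref{good} the source and the candidate extend to a pair in $[p',\sigma']$, and the controller lies on $Z(A,Y)$.

We show that $p'$ can steer. Let $n$ be a large cut, $r=r(n)$ and $\kappa\leq r$. Split the options into $\kappa$ classes of size at least $M/2r$, and let the reader $d$ give the class of $y$. Let $\alpha$ be good, $\pi=(\alpha,\emptyset)$, $s$ the controller of a candidate of $\pi$, and $z<\kappa$. We claim that the union $Q$ of the sets $D_{\pi,v}$ with $v(s)$ in class $z$ is $(\phi^*/(r+1),r)$-dense above $\alpha$ with respect to $\psi^*$ and $\Lambda'$.

Let $E$ be $\Lambda'$-full with $\phi^*_\xi(E)>r+1$ at all leaves $\xi$. By (\ref{normal}) it suffices to prove $\psi_\alpha(Q\cap[E\cap F])>r$ for each $\Lambda$-full $F$ whose complement has $\phi^*_\xi$-value at most $r$ at all leaves. For $\xi\neq s$ we have $\phi^*_\xi(E\cap F)>1$, so there is an option $v(\xi)$ with $\phi^{v(\xi)}_\xi(E\cap F)>1$. The set $E$ contains all extensions of $s$. By (\ref{mix}), at most $rM/2a<M/2r$ options give the complement of $F$ a value greater than $rP$ at $s$. So some $v(s)$ in class $z$ has $\phi^{v(s)}_s(E\cap F)>aP-rP\geq1$. The claim now follows from (G1).

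Finally append blocks, used with empty instructions, until all extensions of the states in $\Omega_n$ that are not good lie in the bad set. Density of $U_n$ follows from Lemma~\ref{dense}, and this also takes care of those states.
\end{proof}

In the remaining case no marks are needed. At a switch, one leaf controls the output and a different leaf controls the later output. These two leaves serve as independent sources.

\begin{lemma}\label{switching}
Suppose that for all large cuts $k$, all $\beta\in\Omega_k$ and all candidates $\eta$ of $\beta$, the set $B\cup\Sigma(k,\eta)$ is thick above $\beta$ for the mixed blocks. Then $p$ can steer.
\end{lemma}
\begin{proof}
Let $n$ be a large cut, $r=r(n)$ and $\kappa\leq r$. Choose cuts $n=k_0<\dots<k_{r^2}$ such that $k_{j+1}$ witnesses all instances of the hypothesis at $k_j$. Let $n=l_0<\dots<l_h=k_{r^2}<l_{h+1}=m$ be consecutive cuts. Write $a_j,M_j,P_j$ for the values at $l_j$, and put $\Pi_j=\prod_{i<j}M_i$. Then $|\Pi_j|\leq|V_{l_j}|\leq M_j$. In the last block retain only $|\Pi_h|$ options, name them by the elements of $\Pi_h$, and mix them with $a_0$ and $|\Pi_h|$ in place of $a$ and $M$ in (\ref{mix}). All the mixed blocks from $n$ to $m$ are then $a_0$-blocks. Let $\phi^\circ$ be the gauge obtained from them by Lemma~\ref{hiding}, with the last interval prolonged to $m$. Since $\psi^*\leq\psi$, that lemma shows that $U_n$ is $(\phi^\circ,r)$-dense above every state.

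\emph{The reader.} For $j<h$ choose $g_j:M_j\times M_j\to\mathbb Z_\kappa$ that takes all values on every rectangle whose sides have size at least $M_j/2a_j^2$. Such a function exists: as $\kappa\leq a_j$, a random function fails with probability at most
$$
a_j4^{M_j}\exp(-M_j^2/4a_j^5)=a_j4^{M_j}\exp(-4M_j)<1.
$$
Let $y_j$ be the reader of the $j$-th grid, and put
$$
d(\rho)=\sum_{j<h}g_j(y_j(\rho),x_j),\qquad\text{where }(x_0,\dots,x_{h-1})=y_h(\rho).
$$

Fix $\alpha$, a candidate $\eta$, a value $z$, and a full $E$ with $\phi^\circ_\tau(E)>1$ at the leaves of $\alpha$. Call $\beta\in\Omega_{l_j}$ \emph{poor} if $\psi^{l_j,m}_\beta(Q(\eta,z)\cap[E])\leq r$. If $\beta$ is poor, then every set of states at the next cut with $\psi_\beta$-value greater than $r$ contains a poor extension of $\beta$. We assume that $\alpha$ is poor and derive a contradiction.

Put $W_j=\{\xi\in V_{l_j}:(\phi^*)^{l_j,m}_\xi(E)>1\}$, so that $W_{h+1}=E$. A \emph{track} is a sequence $(\pi_i,\eta_i)_{i\leq j}$, where $\pi_i=(\beta_i,c^i)$ is a source at $l_i$ and $\eta_i$ is a candidate of it, such that
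\begin{itemize}
\item $\beta_0=\alpha$, $\beta_{i+1}\in D_{\pi_i}$ for $i<j$, and $\eta\subset\eta_0\subset\dots\subset\eta_j$,
\item every $c^i$ binds only coordinates $\geq n$,
\item $\beta_j$ is poor and lies in $[W_j]$.
\end{itemize}

\emph{Some track with $j<h$ ends in an $n$-switch.} Let $D$ consist of $B$ and the states that belong to $\Sigma(n,\eta)$ by virtue of a cut below $l_h$. By Lemma~\ref{hiding}, $\psi^*_\alpha(D\cap U_n\cap[E])>r$. Recall that $\psi^*\leq\psi$ and that $\psi^*$ vanishes outside the sets $D_\pi$. Hence we can choose poor states $\alpha=\beta_0,\dots,\beta_{h+1}$, each in a set $D_\pi$ over its predecessor, with $\psi^*_{\beta_i}(D\cap U_n\cap[E])>r$ for all $i$. The last one lies in $D\cap U_n\cap[E]$. Being poor it is not in $B$, so it contains an $n$-switch at some $l_j$ with $j<h$. If a leaf $\xi$ of $\beta_j$ were outside $W_j$, it would be unmarked. Then (B2), applied to the complement of the part of $E$ above $\xi$, would give $\psi^*_{\beta_j}([E])\leq1$. So $\beta_j\in[W_j]$ and we have the desired track.

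Fix such a track with $j<h$ as large as possible. The output of $\eta_j\res l_j$ in $\beta_j$ determines the values of the readers $y_i$, $i<j$. Call these values $u_i$.

\emph{What a single controller can achieve.} For $\xi\in V_{l_i}$ define $G(\xi)\subseteq\Pi_i\times\mathbb Z_\kappa$ by downward recursion on $i\leq h$. For $i=h$ let $G(\xi)=\{(\bar x,0):\phi^{\bar x}_\xi(E)>1\}$. For $i<h$ let $(\bar x,z')\in G(\xi)$ if there are $u,x_i<M_i$ such that
\begin{equation}\label{plan}
\phi^u_\xi\big\{\xi'\in W_{i+1}:(\bar x^\frown x_i,\;z'-g_i(u,x_i))\in G(\xi')\big\}>1.
\end{equation}
If $\xi\in W_i$, then the projection of $G(\xi)$ to $\Pi_i$ has density greater than $1/2a_0$. For $i=h$ this is the definition of the last mixed gauge. For $i<h$ some option has $\phi^u_\xi(W_{i+1})>P_i$. There are at most $2^{M_i^3}=P_i$ possible sets $G(\xi')$, so one of them occurs on a subset of $W_{i+1}$ of $\phi^u_\xi$-value greater than $1$. Projecting from $\Pi_{i+1}$ to $\Pi_i$ does not decrease density, and the claim follows.

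By the same recursion, $G(\xi)$ is the same for all $\xi\in V_{l_i}$ whose extensions all lie in $E$. So, for a marked leaf $\xi$, a nonempty set of its extensions in $W_{i+1}$ that is defined by a property of $G(\xi')$ contains all of its extensions. This ensures that the sets to which we apply (G1) below are full.

\emph{Using the switch.} Let $s=s(\pi_j,\eta_j)$, and let the leaf $\tau\neq s$ of $\beta_j$ witness the switch. As just shown, there are an option $v(\tau)$ and a set $E_\tau\subseteq W_{j+1}$ with $\phi_\tau^{v(\tau)}(E_\tau)>1$, consisting of the extensions of $\tau$ on which $G$ has a certain value $G_0$. The function
$$
(\bar x,z')\longmapsto z'+\sum_{i<j}g_i(u_i,x_i)
$$
has some constant value $z''$ on a subset of $G_0$ whose projection to $\Pi_{j+1}$ has density at least $1/2a_0\kappa$. At least $M_j/2a_j^2$ values of $x_j$ occur in this subset. Since $s\in W_j$, more than $M_j/2a_j$ options $u$ satisfy $\phi^u_s(W_{j+1})>1$. By the choice of $g_j$ we find such an option $u_j$, and $(\bar x,z')$ in that subset, with $g_j(u_j,x_j)=z-z''$. Thus
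\begin{equation}\label{target}
z'+\sum_{i\leq j}g_i(u_i,x_i)=z.
\end{equation}
Put $v(s)=u_j$, and at every other leaf choose an option that gives $W_{j+1}$ a value greater than $1$. By (G1) there is a poor $\beta_{j+1}\in D_{\pi_j,v}\cap[W_{j+1}]$ whose leaves above $\tau$ lie in $E_\tau$. Since $D_{\pi_j}$ is monochromatic, the track can be continued by $\pi_{j+1}=(\beta_{j+1},c^{j+1})$ and $\eta_{j+1}$ with a controller $\xi$ above $\tau$. Then $(\bar x,z')\in G(\xi)$.

\emph{Finishing.} Suppose that the track has been continued to index $i$, with $j<i<h$, and that its controller $\xi$ has $(\bar x,z')\in G(\xi)$. Choose $u_i$ and $x_i$ as in (\ref{plan}). Use the option $u_i$ and the set in (\ref{plan}) at $\xi$, and treat the other leaves as before. By (G1) we get a poor $\beta_{i+1}\in[W_{i+1}]$. Continue the track with the empty instruction and any candidate extending $\eta_i$. By the maximality of $j$, $(\pi_i,\eta_i)$ is not an $n$-switch. So the next controller extends $\xi$ and lies in the set in~(\ref{plan}). Replace $(\bar x,z')$ by $(\bar x^\frown x_i,z'-g_i(u_i,x_i))$.

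At index $h$ we have $z'=0$ and $\phi^{\bar x}_\xi(E)>1$ for the controller $\xi$. One more application of (G1), with option $\bar x$ at $\xi$, yields a poor $\delta\in[E]\cap U_n$. From $o(\delta,\eta_h)$ the readers $y_i$ read $u_i$ for $i<h$, and $y_h$ reads $\bar x$. By (\ref{target}) and the subsequent updates, $d$ reads $z$. So $\delta\in Q(\eta,z)\cap[E]$, contradicting that $\delta$ is poor.
\end{proof}

\section{The extensions of a minimal degree}\label{final}

We can now combine the preceding results.

\begin{proof}[Proof of Theorem~\ref{main}]
For the initial condition take no marks, $B=\emptyset$, $t=1$, and a stem of large height. From $n$ to $n+1$ let $\psi_\alpha$ count the extensions of $\alpha$, and let $\phi_\tau$ be the number of extensions of $\tau$ divided by $R_0(n)+2$. Lemma~\ref{dense}(3) turns these into an $R_0(n)$-block.

Let $\Gamma_i$ list the total functionals on pairs $(A,Y)$, and list $\omega^{<\omega}$ with every string after its initial segments. We build a sequence of conditions, and cones $\sigma_\nu$ for $\nu\in S$. These will satisfy $\sigma_\mu\subsetneq\sigma_\nu$ if $\mu\subsetneq\nu$, while for incomparable $\mu,\nu$ the strings $\sigma_\mu^{\{x\}}$ and $\sigma_\nu^{\{x\}}$ are incomparable for every $x\in J$. To arrange this we keep for each $\mu$ a reserve cone, initially $\sigma_\mu$. Stage $e$ has four steps.
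\begin{enumerate}
\item[(i)] Apply Lemma~\ref{hif} to $\Phi_e^A$, and Proposition~\ref{code} to $\Gamma_e(A,0^\omega)$ and $e$. These functionals do not consult $Y$.
\item[(ii)] If the $e$-th string $\nu$ is in $S$, choose a cone for it as follows. For the root take the empty string. If $\nu$ has predecessor $\mu$, extend the stem to create a new free coordinate, and take two cones extending the reserve of $\mu$ that have the all-zero and the all-one letter there. One is for $\nu$ and the other is the new reserve. Extend the cone for $\nu$ by applying Lemma~\ref{hif} to $\Phi_{|\nu|}$, Lemma~\ref{canonical} to $\Gamma_{|\nu|}$, and Proposition~\ref{code} to $\Gamma_{|\nu|}$ and $e$. The result is $\sigma_\nu$.
\item[(iii)] For all $i,j\leq e$ and all pairs of solutions of the present stem in turn, apply Lemma~\ref{separate} to $\Gamma_i,\Gamma_j$ and the unique current extensions of the pair. If it yields a tight state, make that the stem.
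\item[(iv)] Lengthen the stem. Then kill $\Phi_0,\dots,\Phi_e$ at each unmarked leaf of this stem, by Lemma~\ref{kill}.
\end{enumerate}
Every choice is made from a countable set, and we always take the first possibility in a fixed enumeration. Let $A=A_S$ be the union of the stems. It belongs to all the conditions, and it depends continuously on $S$. Put $\dg a=\deg_T(A)$, and for $f\in[S]$ put $Y_f=\bigcup_k\sigma_{f\res k}\in K(A)$ and $\dg b_f=\deg_T(A\oplus Y_f)$. Let $\Lambda_e$ be the marking at the end of stage $e$.

\emph{If $X$ is a path of $T(A)$ and $\Phi_e^X=A$, then $X\in\Lambda_e(A)$.} Otherwise all long initial segments of $X$ are unmarked by $\Lambda_e$. Consider step (iv) of a late stage. If the leaf on $X$ is unmarked at that time, then $\Phi_e$ is killed at it. If it is marked, the mark was added after stage $e$, and $\Phi_e$ was killed at a node on $X$ by Proposition~\ref{code}(a). Both cases contradict $\Phi_e^X=A$.

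All stems have unmarked leaves, so for every $e$ some node of $T(A)$ has no extension in $\Lambda_e(A)$. In particular no $\Phi_e$ computes $A$ from every path, and $A$ is not computable. By step (i), $\dg a$ is hyperimmune-free. So every set computable in $A$ is of the form $\Gamma_e(A,0^\omega)$, and by the same step $\dg a$ is minimal.

\emph{Ad 1.} By step (ii), $\dg b_f$ is hyperimmune-free, so every degree below it contains some $\Gamma_i(A,Y_f)$. By Proposition~\ref{code} this degree is $\dg 0$ or at least $\dg a$. By Lemma~\ref{canonical}, the map $I\mapsto\deg_T(A\oplus Y_f^I)$ is an isomorphism from $H(J)\cong L$ onto $[\dg a,\dg b_f]$.

\emph{Ad 2.} The agreement set of two infinite sequences equals that of all their long initial segments. Hence step (iii) gives, for \emph{all} $Y,Y'\in K(A)$:
\begin{equation}\label{meet}
\parbox{0.8\textwidth}{if $\Gamma_i(A,Y)=\Gamma_j(A,Y')$, then $\Gamma_i(A,\cdot)$ factors through $\mathrm{ag}(Y,Y')$ above some initial segment of $Y$.}
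\end{equation}
For $f\neq g$ we have $\mathrm{ag}(Y_f,Y_g)=\emptyset$. So every common lower bound of $\dg b_f$ and $\dg b_g$ is below $\dg a$.

\emph{Ad 3.} Suppose that $C>_TA$ and that $\dg a$ does not cup to $\deg_T(C)$. For $\xi\in T(A)$ let $X_\xi$ be the path that passes through $\xi$ and then turns left or right according to the bits of $C$. Then $A\oplus X_\xi\equiv_TC$. So $X_\xi\equiv_TC$, and $X_\xi$ computes $A$. Thus every $X_\xi$ lies in some $\Lambda_e(A)$, but no $\Lambda_e(A)$ contains them all. It follows that infinitely many applications of Proposition~\ref{code} contribute a path $Z(A,Y)$ of the form $X_\xi$. None of them is from step (i), since $C\not\leq_TA$. Reading off the turns of $Z(A,Y)$, we conclude that for infinitely many $\nu\in S$ there is $Y_\nu\in K(A)$ extending $\sigma_\nu$ such that $C$ is the value of a total functional at $(A,Y_\nu)$.

Fix one representation $C=\Gamma_i(A,Y)$ with $Y\in K(A)$. The members of $H(J)$ through which $\Gamma_i(A,\cdot)$ factors above some initial segment of $Y$ are closed under intersection. Let $I$ be the least one. Then $C\leq_TA\oplus Y^I$, so $I\neq\emptyset$. By (\ref{meet}), $Y_\nu^I=Y^I$ for all the above $\nu$. Hence the strings $\sigma_\nu^I$ are pairwise comparable, and so are these $\nu$. They determine a branch $f\in[S]$ with $Y_f^I=Y^I$. Therefore $\deg_T(C)\leq\dg b_f$.
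\end{proof}

\begin{corollary}
The set of reals whose degree has a strong minimal cover is $\mathbf\Sigma^1_1$-complete, and the set of reals whose degree has the cupping property is $\mathbf\Pi^1_1$-complete. Neither set agrees with a Borel set on the reals of hyperimmune-free minimal degree. The number of strong minimal covers of such a degree can be any finite number, $\aleph_0$, or $2^{\aleph_0}$.
\end{corollary}
\begin{proof}
The two sets are $\Sigma^1_1$ and $\Pi^1_1$ by their definitions. Let $L$ have two elements. By Theorem~\ref{main} the strong minimal covers of $\dg a$ are exactly the degrees $\dg b_f$, and these are distinct. If there are none then $\dg a$ has the cupping property. So $S\mapsto A_S$ reduces ill-foundedness to the first set and well-foundedness to the second. For the last assertion take $S$ with the required number of branches.
\end{proof}

\noindent
The case of no branches shows that the answer to Yates's question is negative.

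\begin{corollary}
There is a hyperimmune-free degree that has neither a strong minimal cover nor the cupping property. The degrees with a strong minimal cover are not closed downwards.
\end{corollary}
\begin{proof}
Let $S$ have one branch, and let $L$ be the diamond with a new top element added. Then $[\dg a,\dg b]$ consists of $\dg a$, incomparable degrees $\dg x$ and $\dg y$, their join, and $\dg b$. The degree $\dg b$ is a strong minimal cover of $\dg x\vee\dg y$, so $\dg x$ does not cup to $\dg b$. Suppose that $\dg c$ is a strong minimal cover of $\dg x$. Then $\dg a$ does not cup to $\dg c$, so $\dg x<\dg c\leq\dg b$ by item~3 of Theorem~\ref{main}. But then $\dg y<\dg c$ and $\dg y\not\leq\dg x$, a contradiction.
\end{proof}

Finally we return to the Muchnik lattice. Every finite chain occurs as an initial segment of $\M_w$~\cite{Terwijn}, but an attempt to build these segments one element at a time can get stuck at any length from three on.

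\begin{corollary}
For every $n\geq3$, $\M_w$ has a linear initial segment with $n$ elements that is not contained in any larger linear initial segment.
\end{corollary}
\begin{proof}
For $n=3$ let $S$ have no branches and let $X=(\dg a]$. For $n>3$ let $S$ have one branch, let $L$ be the chain with $n-2$ elements, and let $X=(\dg b]$. In both cases $X$ is a chain of $n-1$ Turing degrees, so $H(X)$ is a linear initial segment of $H(\DT)\cong\M_w$ with $n$ elements. A larger one would give a degree $\dg c$, strictly above all of $X$, such that $(\dg c]$ is a chain. Then $\dg a$ would not cup to $\dg c$, contrary to Theorem~\ref{main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDL} G. Barmpalias, A. R. Day and A. E. M. Lewis-Pye, \emph{The typical Turing degree}, Proc. London Math. Soc. 109 (2014) 1--39. arXiv:1111.1064.

\bibitem{BL} G. Barmpalias and A. E. M. Lewis, \emph{Measure and cupping in the Turing degrees}, Proc. Amer. Math. Soc. 140 (2012) 3607--3622.

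\bibitem{CGM} M. Cai, N. Greenberg and M. McInerney, \emph{DNR and incomparable Turing degrees}, Forum Math. Sigma 4 (2016). arXiv:1504.02805.

\bibitem{CG} B. Chor and O. Goldreich, \emph{Unbiased bits from sources of weak randomness and probabilistic communication complexity}, SIAM J. Comput. 17 (1988) 230--261.

\bibitem{DJS} R. Downey, C. G. Jockusch and M. Stob, \emph{Array nonrecursive degrees and genericity}, in: Computability, Enumerability, Unsolvability, London Math. Soc. Lecture Note Series 224, Cambridge University Press, 1996, 93--104.

\bibitem{GRS} R. L. Graham, B. L. Rothschild and J. H. Spencer, \emph{Ramsey Theory}, second edition, Wiley, 1990.

\bibitem{Ish} S. Ishmukhametov, \emph{Weak recursive degrees and a problem of Spector}, in: Recursion Theory and Complexity (Kazan, 1997), de Gruyter, 1999, 81--87.

\bibitem{JS} C. G. Jockusch and R. I. Soare, \emph{$\Pi^0_1$ classes and degrees of theories}, Trans. Amer. Math. Soc. 173 (1972) 33--56.

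\bibitem{Kanovei} V. Kanovei, \emph{On non-wellfounded iterations of the perfect set forcing}, J. Symbolic Logic 64 (1999) 551--574.

\bibitem{KM} M. Khan and J. S. Miller, \emph{Forcing with bushy trees}, Bull. Symbolic Logic 23 (2017) 160--180. arXiv:1503.08870.

\bibitem{KL} M. Kumabe and A. E. M. Lewis, \emph{A fixed-point-free minimal degree}, J. London Math. Soc. 80 (2009) 785--797.

\bibitem{Lachlan} A. H. Lachlan, \emph{Distributive initial segments of the degrees of unsolvability}, Z. Math. Logik Grundlagen Math. 14 (1968) 457--472.

\bibitem{Lerman} M. Lerman, \emph{Degrees of Unsolvability}, Springer, 1983.

\bibitem{Lewis07} A. E. M. Lewis, \emph{$\Pi^0_1$ classes, strong minimal covers and hyperimmune-free degrees}, Bull. London Math. Soc. 39 (2007) 892--910. arXiv:0711.0287.

\bibitem{Lewis08} A. E. M. Lewis, \emph{On a question of Slaman and Groszek}, Proc. Amer. Math. Soc. 136 (2008) 3663--3668.

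\bibitem{RS} A. Ros{\l}anowski and S. Shelah, \emph{Norms on possibilities I: forcing with trees and creatures}, Mem. Amer. Math. Soc. 141 (1999), no. 671.

\bibitem{Spector} C. Spector, \emph{On degrees of recursive unsolvability}, Ann. of Math. 64 (1956) 581--592.

\bibitem{Terwijn} S. A. Terwijn, \emph{The finite intervals of the Muchnik lattice}, arXiv:math/0606728, 2006.

\end{thebibliography}

\end{document}
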